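# Gradient blow-up with bounded fields in Born–Infeld electrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, compactly supported data for the Born–Infeld equations in $\mathbb R^{1+3}$ whose solution stays bounded while its gradient blows up in finite time. The system is totally linearly degenerate, so the continuation principle conjectured by Majda for such systems fails, in both two and three space dimensions. The singularity is modelled on a smooth spiral self-similar minimal graph in $\mathbb R^{1,4}$ that is Lipschitz and uniformly timelike.

## 1. Introduction

The Born–Infeld equations [BI] are
$$
\partial_tB+\nabla\times\frac{\partial\mathcal H}{\partial D}=0,\qquad 
\partial_tD-\nabla\times\frac{\partial\mathcal H}{\partial B}=0,\qquad \nabla\cdot B=\nabla\cdot D=0,\tag{BI}
$$
where $\mathcal H=\sqrt{1+|B|^2+|D|^2+|D\times B|^2}$. They are hyperbolic at every finite $(B,D)$, and all their characteristic fields are linearly degenerate [Bo, Br, Sp]. The usual mechanism of shock formation is therefore absent. The basic large-data question is whether a smooth solution can break down while the fields stay bounded.

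Majda [Ma, p. 89] conjectured that a totally linearly degenerate symmetric hyperbolic system in $n$ space dimensions "typically has smooth global solutions" for $H^s$ data, $s>n/2+1$, "unless the solution itself blows up in finite time". We quote the formulation in [HY]; see also [WW, DXY, GY].

**Previous results.**

- Speck [Sp] proved global existence for (BI) with small data. For timelike minimal graphs the analogous results are due to Brendle [Bre], Lindblad [Li] and Allen–Andersson–Isenberg [AAI].
- Majda's conjecture has been verified for special classes of data for membranes and Chaplygin gases [WW, DXY, GY]. For diagonal linearly degenerate systems in one dimension, boundedness implies continuation [LP].
- Large plane waves of (BI) can break down, but the energy density then becomes infinite [Br].
- Singularities of timelike minimal submanifolds are known for closed surfaces [NT, Wo] and near the Simons cone [BMP]. These are not Lipschitz, uniformly timelike graphs.
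- Duan [Du] constructed global generalized solutions with large data for a dissipative limit of Brenier's augmented Born–Infeld system.

To my knowledge, no bounded solution of (BI) with smooth data was known to become singular.

**Theorem 1.** *There are $t_0>0$, a circle $\mathcal S\subset\mathbb R^3$, and a solution $(B,D)$ of* (BI) *on $[-t_0,0)\times\mathbb R^3$ such that:*

1. *$(B,D)$ is supported in a fixed ball and is $C^\infty$ on $([-t_0,0]\times\mathbb R^3)\setminus(\{0\}\times\mathcal S)$;*
2. *$(B,D)$ is bounded;*
3. *$C^{-1}|t|^{-1}\le\|\nabla(B,D)(t)\|_{L^\infty}\le C|t|^{-1}$.*

*There is also such a solution independent of $x_3$, with $\mathbb R^3$ replaced by $\mathbb R^2$ and $\mathcal S$ by a point.*

The main step is the following result. Put $\Omega=((-\infty,0]\times\mathbb R^2)\setminus\{0\}$, and let $(r,\theta)$ be polar coordinates on $\mathbb R^2$.

**Theorem 2.** *For every sufficiently large integer $k$ there are $\omega>0$ and a nonzero $u_0\in C^\infty(\Omega;\mathbb C)$ of the form*
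$$u_0=r^{1-i\omega}e^{ik\theta}f(t/r)\tag{1.1}$$
*whose graph is a timelike minimal submanifold of $\mathbb R^{1,4}$.*

By self-similarity, $\partial u_0$ is bounded, the graph is uniformly timelike, and $\|\nabla^2u_0(t)\|_\infty$ is a positive multiple of $1/|t|$.

**Corollary 3.** *For $n=2,3$ there is a totally linearly degenerate symmetric hyperbolic system with the following property. Some smooth data, constant outside a ball, give a solution that stays in a compact subset of the state space and whose gradient blows up in finite time.*

*Proof.* By [Br, BY] (see also [Du, §2.2]), the variables $(\tau,b,d,v)=(1,B,D,D\times B)/\mathcal H$ solve the symmetric system
$$
\begin{aligned}
\mathbf Db&=b\cdot\nabla v-\tau\nabla\times d,& \mathbf D\tau&=\tau\nabla\cdot v,\\
\mathbf Dd&=d\cdot\nabla v+\tau\nabla\times b,& \mathbf Dv&=b\cdot\nabla b+d\cdot\nabla d+\tau\nabla\tau,
\end{aligned}
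$$
where $\mathbf D=\partial_t+v\cdot\nabla$. The state space is $\{\tau>0\}$, and the system is rotation invariant.

In the direction $x_1$ the speeds are $v_1$ and $v_1\pm a$, with $a^2=\tau^2+b_1^2+d_1^2$. Plane waves satisfy $(\partial_t+(v_1\mp a)\partial_1)(v_1\pm a)=0$. So the differential of $v_1\pm a$ is a left eigenvector for $v_1\mp a$, and it annihilates the other two eigenspaces. All fields are therefore linearly degenerate, and Theorem 1 applies. ∎

This disproves the conjecture as a statement about all $H^s$ data. We do not prove that the singularity is stable, so a version restricted to generic data is not excluded. We make no claim about small data or about the Chaplygin gas itself.

**Idea of the proof.** The ODE for $f$ is singular on the backward characteristic cone of the origin, which we call the *horizon*. At such a point one generally expects only finite smoothness, as with the sonic point in [MRRS]. We tune the amplitude and $\omega$ so that the horizon is degenerate. Every nearby solution that reaches it is then $C^\infty$, with the same Taylor series from both sides. We reach this horizon by shooting from the axis and from the exterior. For large $k$ the shooting is governed by an explicit averaged system.

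Spiral self-similarity appears in gravitational collapse [HE]. The relation between Born–Infeld fields and branes is classical [Gi]. Our last step solves backwards from the singular time, as in [Me].

## 2. The profile equation

Write points of $\mathbb R^{1,4}$ as $\gamma=(t,z,w)\in\mathbb R\times\mathbb C\times\mathbb C$, with $\langle\gamma,\gamma\rangle=-t^2+|z|^2+|w|^2$. For $k\ge2$ and $\alpha>0$ put
$$\varepsilon=1/k,\qquad \Lambda=1+\alpha^2,\qquad A=\operatorname{diag}(1,1+i\alpha,1),\qquad Z=\operatorname{diag}(0,i,ik).$$
We use the functions $r=|z|$, $\zeta=t/r$, $W=kw$, $N=-\langle\gamma,\gamma\rangle$, and
$$
m=\langle A\gamma,A\gamma\rangle=\alpha^2r^2-N,\qquad h=\langle A\gamma,Z\gamma\rangle=\alpha r^2,\qquad R^2=\langle Z\gamma,Z\gamma\rangle=r^2+|W|^2,
$$
$$\Delta=h^2-mR^2=r^2N-m|W|^2 .$$

Consider $X(\sigma,\vartheta,\lambda)=e^{\sigma A+\vartheta Z}\gamma(\lambda)$, where the curve $\gamma$ satisfies
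$$\langle\gamma',\gamma'\rangle=\Delta,\qquad\langle\gamma',A\gamma\rangle=0,\qquad\langle\gamma',Z\gamma\rangle=0.\tag{2.1}$$
The induced metric is
$$g=e^{2\sigma}(m\,d\sigma^2+2h\,d\sigma\, d\vartheta+R^2d\vartheta^2+\Delta\, d\lambda^2).$$
Its determinant is $-e^{6\sigma}\Delta^2$, so it is Lorentzian where $\Delta\ne0$. The minimal surface equation $\Box_gX=0$ becomes
$$\gamma''=\mathcal M\gamma,\qquad \mathcal M=R^2(A^2+A)-h(2A+1)Z+mZ^2.\tag{2.2}$$

Using the Minkowski gradient, $\mathcal M\gamma=\frac12\nabla\Delta+3(R^2A-hZ)\gamma$. If $\kappa_0,\kappa_1,\kappa_2$ are the defects in the three constraints (2.1), it follows that
$$\kappa_0'=6(R^2\kappa_1-h\kappa_2),\qquad \kappa_1'=\kappa_0,\qquad\kappa_2'=0.\tag{2.3}$$
Thus the constraints propagate.

With $\tilde m=m-2\varepsilon^2R^2$, the components of (2.2) are
$$
t''=2R^2t,\qquad z''=\big[t^2+r^2+(2-\alpha^2+3i\alpha-\varepsilon^2)|W|^2\big]z,\qquad \varepsilon^2W''=-(\tilde m+3i\varepsilon h)W.\tag{2.4}
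$$
Put $J=\operatorname{Im}(\bar zz')$. Then (2.1) and (2.4) give
$$J=-\varepsilon\operatorname{Im}(\bar WW'),\qquad J'=3h|W|^2,\qquad N'=2\alpha J.\tag{2.5}$$

**Graphs.** On an interval where $r>0$ and $\zeta'\neq0$, the surface is the graph of a function (1.1), with $\omega=k\alpha$. Moreover $\Delta\ne0$ there. Indeed, if $\Delta=0$, then $\operatorname{span}(A\gamma,Z\gamma)$ is a degenerate plane. A null vector orthogonal to such a plane lies in it, so (2.1) would give $\zeta'=0$. The graph is therefore timelike and minimal.

**The axis.** For $b\ge0$ we seek
$$\gamma_b=\big(\tilde t(e^{2\lambda}),\ e^\lambda\tilde z(e^{2\lambda}),\ e^{k\lambda}\tilde w(e^{2\lambda})\big),\qquad(\tilde t,\tilde z,\tilde w)(0)=(-1,1,b).$$
Up to polynomial terms divisible by $e^{2\lambda}$, the equations are
$$\partial_\lambda^2\tilde t=0,\qquad(\partial_\lambda^2+2\partial_\lambda)\tilde z=(\tilde t^2-1)\tilde z,\qquad(\partial_\lambda^2+2k\partial_\lambda)\tilde w=k^2(\tilde t^2-1)\tilde w .$$
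This is a regular singular system with triangular linear part. Its indicial factors $4j^2$, $4j(j+1)$, $4j(j+k)$ are nonzero for $j\ge1$. It therefore has a unique convergent power series solution, which depends continuously on $b$.

The defects $\kappa_i$ are power series in $e^{2\lambda}$ without constant term, so they vanish by (2.3). The map $X$ is smooth in $(\sigma,e^{\lambda+i\vartheta})$ and has a horizontal tangent plane on the axis. So it is a smooth timelike minimal graph near the axis.

## 3. The horizon and the exterior

### 3.1 The limiting parameters

Where $m>0$, define
$$q=\sqrt m,\qquad p=h/q,\qquad K=pA-qZ,\qquad \Phi=r^2N/q .$$
We use a second coordinate $\beta>-1/\alpha$ in place of $\zeta$, defined by
$$\zeta=\frac{\beta-\alpha}{\sqrt{1+\beta^2}} .$$
With $\xi=1+\alpha\beta$, we have $d\zeta/d\beta=\xi(1+\beta^2)^{-3/2}>0$. The value $\beta=\alpha$ corresponds to $t=0$.

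At the point $(\beta-\alpha,\sqrt{1+\beta^2},0)$ one finds $q=\xi$, $N=\Lambda-2\xi$ and $\Phi=\Psi(\beta)$, where
$$\alpha^2\Psi=-2\xi^2+(\Lambda+4)\xi-4\Lambda+\Lambda^2/\xi.\tag{3.1}$$
Note that $\Psi'''<0$. The equations $\Psi'=\Psi''=0$ are equivalent to $\Lambda=6\xi-4$ and $\Lambda^2=2\xi^3$. They lead to
$$\xi^3-18\xi^2+24\xi-8=0 .$$
This cubic equals $-136$ at $16$ and $111$ at $17$. Fix a root $\xi_*\in(16,17)$, and let $\Lambda_*\in(92,98)$, $\alpha_*$, $\beta_*$, $\zeta_*$, $\Psi_*$ be the corresponding objects. They have three properties.

- $\Psi_*$ is strictly decreasing, since $\Psi_*'$ is strictly concave with maximum $0$.
- $\Psi_*(\beta_*)>0$ and $\zeta_*<-1$, since $\Lambda_*>2\xi_*$.
- $\partial_\alpha\Psi'\ne0$ at $(\beta_*,\alpha_*)$, since there $\Psi''=0$ and $\partial_\Lambda\partial_\xi(\alpha^2\Psi)=1-2\Lambda_*/\xi_*^2>0$.

### 3.2 Variables that are regular at $\Delta=0$

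We have $\langle K\gamma,A\gamma\rangle=0$, $\langle K\gamma,Z\gamma\rangle=\Delta/q$ and $\langle K\gamma,K\gamma\rangle=-\Delta$. By (2.1), the vector $n=\gamma'-K\gamma$ is null and orthogonal to $A\gamma$.

Write $n(F)=dF(n)$. If $F$ is homogeneous of degree $l$ and invariant under rotations of $z$ and $w$, then $F'=lpF+n(F)$. In particular $K'=pK+n(p)A-n(q)Z$. Since $\mathcal M-K^2-pK=-(\Delta/m)(A^2+A)$, we obtain
$$n'=-Kn-\frac\Delta m(A^2+A)\gamma-n(p)A\gamma+n(q)Z\gamma.\tag{3.2}$$

Suppose $w\ne0$ and $\operatorname{Im}(\bar zn_z)\neq0$. In the frame rotated so that $z$ and $w$ are positive, write
$$n=c\,r^2\,v,\qquad v=(v_t,\ v_r-i,\ P),\qquad S=|W|/r,$$
with $c,v_t,v_r$ real and $P$ complex. The definition of $n$ gives
$$c\,r^3=\Phi-J.\tag{3.3}$$

All the new variables are scale invariant. In the rest of this section we evaluate functions at $\gamma=(\zeta,1,\varepsilon S)$. The constraints become
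$$c=\frac{\Delta}{q(1-S\operatorname{Im}P)},\qquad v_r-\zeta v_t=\hat\alpha:=\alpha-\varepsilon S\operatorname{Re}P,\qquad v_t^2-v_r^2=1+|P|^2.\tag{3.4}$$
We use the branch on which $\nu:=v_t-\zeta v_r$ is positive. It is given by
$$\nu^2=\hat\alpha^2+(1-\zeta^2)(1+|P|^2),\qquad v_t+v_r=\frac{\nu+\hat\alpha}{1-\zeta},\qquad v_t-v_r=\frac{1+|P|^2}{v_t+v_r}.$$
These are smooth functions of $(\zeta,S,P,\alpha,\varepsilon)$ near $P=0$, $\varepsilon=0$, for $-1/\alpha<\beta\le\alpha$. At $P=0$, $\varepsilon=0$ we have
$$(v_t,v_r)=(\sqrt{1+\beta^2},\beta),\qquad\nu=\frac{\xi}{\sqrt{1+\beta^2}},\qquad v(\Phi)=\frac{\Psi'(\beta)}{\sqrt{1+\beta^2}}.\tag{3.5}$$
The last identity holds because $(v_t,v_r)=\sqrt{1+\beta^2}\,\partial_\beta(\beta-\alpha,\sqrt{1+\beta^2})$ and $d\Phi$ is homogeneous of degree two.

Let a dot denote $d/ds$, where $ds=r\,d\lambda$. Differentiating (3.3) and using (2.5) gives $(cr^3)'=3p\Delta/q+n(\Phi)$. Hence
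$$\dot c=c\chi,\qquad\chi=v(\Phi)-3pS\operatorname{Im}P-3cv_r.\tag{3.6}$$
Next, $W'=(p-ikq)W+kn_w$, and the last component of (3.2) is
$$n_w'=(ikq-p)n_w+\big[i\,n(q)-\varepsilon n(p)-2\varepsilon\Delta/m\big]W.$$
Since $P=\bar Wn_w/(|W|cr^2)$, we obtain the closed system
$$
\begin{aligned}
\dot\zeta&=c\nu,\qquad\qquad\dot S=c\,(k\operatorname{Re}P-v_rS),\\
\dot P&=ik\Big(2q-\frac{c\operatorname{Im}P}{S}\Big)P-(3p+\chi+2cv_r)P+S\Big[i\,v(q)-\varepsilon v(p)-\frac{2\varepsilon}{q}(1-S\operatorname{Im}P)\Big].
\end{aligned}\tag{3.7}
$$
This system is smooth across $\Delta=0$, and the sign of $c$ is preserved.

Conversely, each $(\zeta,S,P)$ with $c\ne0$ defines, through (3.4), Cauchy data satisfying (2.1). An orbit of (3.7) with $c\neq0$ lifts to a solution of (2.1)–(2.2) by quadratures for $r$ and the two phases. It therefore gives a timelike minimal graph. Its profile satisfies $|f|=\varepsilon S$ and
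$$\frac1f\frac{df}{d\zeta}=\frac{kP/S-(1-ik\alpha)v_r+ik}{\nu}.\tag{3.8}$$

We need two estimates. Their constants are independent of $k$ on compact sets of the variables. First, put
$$Q=P+\varepsilon S\,\frac{v(q)|_{P=0}}{2q}.$$
The formulas for $v$ show that $v(q)=v(q)|_{P=0}+O(|P|^2+\varepsilon)$. Also $\varepsilon\dot S=O(|c||P|+\varepsilon)$. Thus (3.7) gives
$$\dot Q=\Big[ik\Big(2q-\frac{c\operatorname{Im}P}{S}\Big)-3p-\chi\Big]Q+O\big((|c|+|Q|)|Q|+\varepsilon\big).\tag{3.9}$$
The large coefficient is purely imaginary, so it does not affect $|Q|$.

Second, put $\Gamma=\Psi(\beta)-(1+\beta^2)^{3/2}c$. By (3.4)–(3.6), along orbits with $c\ne0$,
$$\frac{d\Gamma}{d\beta}=O(|P|+\varepsilon),\qquad qS^2=\Phi-c(1-S\operatorname{Im}P)=\frac{\Gamma}{(1+\beta^2)^{3/2}}+O(|P|+\varepsilon).\tag{3.10}$$

### 3.3 Trapping and the degenerate horizon

**Lemma 4.** *Fix a sufficiently small $\delta>0$, and let $(\alpha,\varepsilon)$ be sufficiently close to $(\alpha_*,0)$. Then (3.7) has a smooth curve of equilibria $Y(\beta)$, $|\beta-\beta_*|\le\delta$, on which $c=0$ and $P=O(\varepsilon)$.*

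*Suppose an orbit satisfies $|\beta-\beta_*|,|c|,|P|\le\delta$ at $s=0$. For $s\ge0$, as long as $|\beta-\beta_*|\le\delta$,*
$$|c|\le C\delta,\qquad|P|\le|P(0)|+C\varepsilon,\qquad|\Gamma-\Gamma(0)|\le C(|P(0)|+\varepsilon).$$
*If $|\beta-\beta_*|\le\delta$ for all $s\ge0$, the orbit converges to some $Y(\beta_\infty)$.*

*Proof.* In the region $|\beta-\beta_*|\le\delta$, $|c|\le C\delta$, $|P|\le2\delta$, the identity in (3.10) keeps $S$ close to a fixed positive number. Also $p$ is bounded below there, and $\chi=O(\delta)$ by (3.5).

Since $\beta$ is monotone and $dc/d\beta$ is bounded, the bound on $c$ persists. By (3.9), $\frac d{ds}|Q|\le-p|Q|+C\varepsilon$, which gives the bound on $P$. The bound on $\Gamma$ follows from (3.10).

The equation $\Delta=0$ determines $S$ as a function of $\beta$. On this set, the equation $\varepsilon\dot P=0$ has a solution $P$ that is smooth in $(\beta,\alpha,\varepsilon)$ and vanishes at $\varepsilon=0$, by the implicit function theorem. This defines $Y$. On the same set,
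$$\partial_P\dot P=2ikq-3p+O(\delta),\tag{3.11}$$
and this real-linear map has negative definite symmetric part.

If the orbit remains in the region, then $\beta$ converges and $\int|c|\,ds<\infty$. Hence $S$ converges and $c\to0$. Let $P_\infty$ be the $P$-component of $Y(\beta_\infty)$. Then (3.11) gives $\frac d{ds}|P-P_\infty|\le-p|P-P_\infty|+o(1)$, so $P\to P_\infty$. ∎

Let $\bar\chi(\beta,\alpha,\varepsilon)$ be the value of $\chi$ at $Y(\beta)$. It is smooth, and it equals $\Psi'/\sqrt{1+\beta^2}$ at $\varepsilon=0$. By §3.1, at $(\beta_*,\alpha_*,0)$ we have
$$\bar\chi=\bar\chi_\beta=0,\qquad\bar\chi_{\beta\beta}<0,\qquad\bar\chi_\alpha\ne0.$$
The implicit function theorem gives $(\beta_k,\alpha_k)\to(\beta_*,\alpha_*)$ at which $\bar\chi=\bar\chi_\beta=0$, with $\varepsilon=1/k$.

**From now on $\alpha=\alpha_k$.** Let $\zeta_k$ correspond to $\beta_k$. For $\delta$ small, strict concavity gives
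$$\bar\chi(\beta_k)=0,\qquad\bar\chi(\beta)<0\quad\text{for }\beta\neq\beta_k,\ |\beta-\beta_*|\le\delta.\tag{3.12}$$

In the coordinates $(\zeta,c,P)$, the linearization at $Y(\beta)$ has the eigenvalues $0$ and $\bar\chi(\beta)$, and those of (3.11). So the curve $Y$ is normally attracting at each $\beta\ne\beta_k$: orbits that start near $Y(\beta)$ converge to equilibria near $Y(\beta)$. In particular:

**(O)** Convergence to some $Y(\beta_\infty)$ with $\beta_\infty\in(\beta_*-\delta,\beta_k)$ is an open condition on the initial point. The same holds for $\beta_\infty\in(\beta_k,\beta_*+\delta)$.

### 3.4 The exterior solution

**Proposition 5.** *For large $k$, (3.7) has an orbit with $c<0$ that covers $\zeta_k<\zeta\le0$ and converges to $Y(\beta_k)$.*

*Proof.* Start at $\beta=\beta_*+\delta$, $P=0$, with $S$ chosen so that
$$\Gamma(0)\in[\Psi_*(\beta_*+\delta/2),\ \Psi_*(\beta_*-\delta/2)].$$
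Then $-\delta\le c<0$, so $\beta$ decreases. By Lemma 4, $\Gamma=\Gamma(0)+O(\varepsilon)$. Since $c<0$ means $\Psi(\beta)<\Gamma$, the orbit cannot reach $\beta_*-\delta$. It converges to $Y(\beta_\infty)$, where $\Psi_*(\beta_\infty)=\Gamma(0)+o(1)$ as $k\to\infty$.

The two endpoint values of $\Gamma(0)$ give limits on opposite sides of $\beta_k$. By (O) and connectedness, some intermediate value gives $\beta_\infty=\beta_k$.

Follow this orbit backwards, using $\beta\in[\beta_*+\delta,\alpha]$ as the independent variable. As long as $|P|\le\sqrt\varepsilon$, (3.10) gives $\Gamma=\Gamma(0)+o(1)$. Since $\Psi_*$ decreases, both $-c$ and $S$ stay between positive constants independent of $k$. Then (3.9) and Gronwall's inequality give $P=O(\varepsilon)$. The orbit therefore reaches $\beta=\alpha$, which is $\zeta=0$. ∎

## 4. The averaged interior system

In this section $\alpha=\alpha_*$ and $w=0$. In the region $t<0$, $N>0$, $m\ge0$, define $T>0$ and $y\ge0$ by
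$$N=T^2,\qquad m=\Lambda T^2\sinh^2y .$$
Then $e^{-2y}=1-2\xi/\Lambda$, so $y$ is an increasing function of $\beta$. Moreover
$$\Phi=\frac{T^3}{\varphi(y)},\qquad\Psi_*=\frac{\Lambda^{3/2}e^{-3y}}{\varphi(y)},\qquad\text{where}\quad\varphi(y)=\frac{\alpha^2\sqrt\Lambda\,\sinh y}{1+\Lambda\sinh^2y}.$$
As a function of $y$, $\Psi_*$ decreases strictly from $\infty$ to $0$.

Let $G=\varphi'/\varphi$. It has a single zero $y_1$, is positive before it and negative after it, and tends to $-1$ at infinity. At the value $y_*$ corresponding to $\beta_*$ we have $G=-3$. Hence $y_*>y_1$.

For a parameter $I\ge0$, consider the following system, in which dots denote $d/d\tau$:
$$
\begin{gathered}
\dot y=H,\qquad\dot T=jT,\qquad\dot H=G(j^2-E)-3jH,\qquad(y,T,H)(0)=(0,1,1),\\
(j,E)=I\varphi(y)T^{-3}(\sinh3\tau,\ \cosh3\tau).
\end{gathered}\tag{4.1}
$$
It is smooth at $y=0$, because $G\varphi=\varphi'$. Section 5 shows that it describes the limit $k\to\infty$. For $I=0$ the solution is $y=\tau$.

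**Lemma 6.** *Let $y_\flat>y_1$. There is $I_1>0$ such that for $0<I\le I_1$ the solution of (4.1) exists for all $\tau\ge0$, has $H>0$, and satisfies*
$$y\to y_\infty(I)\in[y_\flat,\infty),\qquad j\to1,\qquad a:=\frac H{1-j}\to1 .$$
*Moreover $j<1$ throughout, and $y_\infty(I_1)=y_\flat$.*

*Proof.* We have $\frac{dj}{d\tau}=(GH-3j)j+3E$ and $\dot E=(GH-3j)E+3j$. So the quantity $H^2-1-j^2+2E$ has derivative $-6j$ times itself. It vanishes initially, and therefore
$$H^2=1+j^2-2E.\tag{4.2}$$
While $y>0$ we have $E>j\ge0$, so $H^2<(1-j)^2$. It follows that $j<1$, $E<1$ and $|a|<1$. At a zero of $H$,
$$\dot H=-\tfrac12G(1-j^2).\tag{4.3}$$
Put $F=\frac12(j+E)\Psi_*(y)=\frac12\Lambda^{3/2}Ie^{3(\tau-y)}T^{-3}$. Direct differentiation gives
$$\dot a=\tfrac12(1-a^2)\big(3H-G(1+j)\big),\qquad\frac{\dot F}F=3(1-j-H)=3(1-j)(1-a)\ge0.\tag{4.4}$$

Let $\mathcal I$ be the set of $I>0$ for which $y$ reaches $y_1$ with $H>0$ up to and including that time. It is open and contains all small $I$.

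Let $I\in\mathcal I$. By (4.3), $H$ stays positive after $y$ passes $y_1$. The bounds above make the solution global. By (4.4), $1-a$ decays exponentially, locally uniformly in $I$. So $F$ increases to a finite limit $F_\infty(I)$, which is continuous in $I$.

Since $F(0)\le F<\Psi_*(y)$, the limit $y_\infty$ is finite. As $\dot H$ is bounded, $H\to0$. Then $a\to1$ forces $j\to1$, and (4.2) gives $E\to1$. Thus $\Psi_*(y_\infty)=F_\infty$, and $y_\infty$ is continuous on $\mathcal I$. By continuous dependence, $y_\infty\to\infty$ as $I\to0$.

Let $(0,I^*)$ be the first component of $\mathcal I$. It remains to show that $y_\infty$ takes the value $y_\flat$ there; we then let $I_1$ be the first such parameter.

Suppose not. Then $F\le\Psi_*(y_\flat)$ for all $I<I^*$, and in particular $I^*<\infty$. While $y\le y_1$,
$$j\le F/\Psi_*(y)\le j_0:=\Psi_*(y_\flat)/\Psi_*(y_1)<1 .$$
By (4.4), the time $\tau_1$ at which $y=y_1$ satisfies
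$$3(1-j_0)\tau_1-3y_1\le\log\big(\Psi_*(y_\flat)/F(0)\big).$$
So $\tau_1$ stays bounded as $I\uparrow I^*$. The solution with $I=I^*$ therefore reaches $y_1$ in finite time, with $H\ge0$.

By (4.3), $H$ cannot vanish where $y<y_1$, for it would then become negative. It cannot vanish where $y=y_1$, because the set $\{y=y_1,H=0\}$ is invariant in both time directions. Hence $I^*\in\mathcal I$, a contradiction. ∎

We let $y_\flat$ correspond to $\beta_*-\delta/2$, with $\delta$ so small that $y_\flat>y_1$. We fix the resulting $I_1$.

## 5. The interior solution

### 5.1 Passing to the limit

For $b=0$ the solution is flat: $t=-\cosh\rho$ and $z=\sinh\rho$, with $\rho'=\sinh\rho$. Define $\lambda_c$ by $\alpha_*\sinh\rho(\lambda_c)=1$. Fix $\lambda_1>\lambda_c$ in the interval of existence of this solution. For $\lambda_0\in(\lambda_c,\lambda_1]$, to be chosen later, put
$$M(b)=\int_{-\infty}^{\lambda_0}e^{-2\lambda}|W|^2\,d\lambda .$$

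With $\hat z=e^{-\lambda}z$, the first two equations of (2.4) are
$$t''=2(r^2+|W|^2)t,\qquad\hat z''+2\hat z'=\big(t^2-1+r^2+O(|W|^2)\big)\hat z.$$
Integrate these and (2.5) from $-\infty$, and apply Gronwall's inequality. If $M(b)\le M_0$ with $M_0$ small, then $t,\hat z,N$ are within $O(M_0)$ of their flat values in $C^1(-\infty,\lambda_0]$. They also converge to $-1,1,1$ at $-\infty$, uniformly in $k$ and $b$, and $t+1=O(e^{2\lambda})$.

Since $|w|^2=t^2-r^2-N$, the function $\tilde m$ is a polynomial in $t,r,N$ with bounded coefficients. We can therefore fix $M_0$ and $\kappa>0$, independent of $\lambda_0$ and of large $k$, such that $M(b)\le M_0$ implies
$$\zeta'>0\ \text{ on }(-\infty,\lambda_0],\qquad\tilde m'\ge\kappa\ \text{ on }[\lambda_c-1,\lambda_0].\tag{5.1}$$
The solution cannot cease to exist while the integral defining $M$ is at most $M_0$, because $W$ then solves a linear equation with bounded coefficients.

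Put $\mathcal E=\varepsilon^2|W'|^2+\tilde m|W|^2$. By (2.4) and (2.5),
$$\mathcal E'=\tilde m'|W|^2+6hJ,\qquad\tfrac12\varepsilon^2(|W|^2)''=\varepsilon^2|W'|^2-\tilde m|W|^2=\mathcal E-2\tilde m|W|^2.\tag{5.2}$$

**Lemma 7.** *Take solutions $\gamma_b$ with $k\to\infty$ and $M(b)\le M_0$. Along a subsequence, $(t,z)$ converges to a limit that is flat for $\lambda\le\lambda_c$. For $\lambda>\lambda_c$ set $\tau=\int_{\lambda_c}^\lambda h\,m^{-1/2}d\lambda$. Then there is $I\ge0$ such that, in the limit,*
$$J=I\sinh3\tau,\qquad\frac{\mathcal E}{2\sqrt m}=I\cosh3\tau,$$
*and $(y,T)$ solves (4.1).*

*The quantities $t,z,t',z',N,J,\mathcal E$ converge locally uniformly for $\tau>0$, and $W$ stays locally bounded. This continues beyond $\lambda_0$ for as long as the solution of (4.1) has $H>0$. Finally, $\lim M(b)\le CI\sqrt{\lambda_0-\lambda_c}$.*

*Proof.* Pass to a subsequence such that, on $(-\infty,\lambda_0]$:

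- $t,z,N$ converge uniformly;
- $|W|^2d\lambda$ converges weakly to a finite measure $\mu$;
- $t',z',J,\mathcal E$, which have bounded variation, converge pointwise.

Since $w\to0$ in $L^2$, the limit has $N=t^2-r^2$, and $\tilde m\to m$ uniformly.

*Before the turning point.* On any half-line $(-\infty,\lambda]$ where the limit $m$ is negative, (5.2) gives $(|W|^2)''\ge\eta^2k^2|W|^2$ for some $\eta>0$. Hence $(|W|^2)'\ge\eta k|W|^2$. The contribution to $M(b)$ of any strictly smaller half-line therefore tends to zero. So the limit is flat up to the first zero of $m$, which must be $\lambda_c$. Before that point, $\mu$, $J$ and $\mathcal E$ vanish.

*At the turning point.* By (5.1), $\kappa(\lambda-\lambda_c)\le m\le C(\lambda-\lambda_c)$ on $[\lambda_c,\lambda_0]$. On compact subsets of $(\lambda_c,\lambda_0]$, the quantity $|W|^2\le\mathcal E/\tilde m$ is bounded. So $t',z',J,\mathcal E$ converge uniformly there. The second identity in (5.2) then gives
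$$d\mu=\frac{\mathcal E}{2m}\,d\lambda\qquad\text{for }\lambda>\lambda_c .$$
Since $\mu$ is finite and $1/m$ is not integrable, $\mathcal E(\lambda_c+)=0$. The first identity in (5.2), together with (5.1), gives $\mathcal E(\lambda_c+)\ge\kappa\mu(\{\lambda_c\})$. So $\mu$ has no atom, and $t',z',J$ are continuous at $\lambda_c$.

*After the turning point.* Replace $|W|^2$ by $\mathcal E/(2m)$ in (2.5) and in the first identity of (5.2). This gives
$$\frac{dJ}{d\tau}=3\,\frac{\mathcal E}{2\sqrt m},\qquad\frac d{d\tau}\frac{\mathcal E}{2\sqrt m}=3J .$$
Since $J=0$ at $\tau=0$, the stated formulas follow. Thus $j=J/\Phi$ and $E=\mathcal E/(2r^2T^2)$. The equation $N'=2\alpha J$ becomes $dT/d\tau=jT$.

Write $t=-T\cosh\rho$ and $r=T\sinh\rho$. Then $\alpha\cosh\rho=\sqrt\Lambda\cosh y$, so $H:=dy/d\tau=\rho'/r$. This equals $1$ at $\lambda_c$. The first constraint in (2.1) becomes
$$T^2\rho'^2-T'^2+J^2/r^2+\mathcal E=r^2T^2 .$$
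Using $TT'=\alpha J$ and dividing by $r^2T^2$ gives (4.2). Differentiating (4.2) where $H>0$ gives the last equation of (4.1).

The limit equations for $(t,z,t',z',N,J,\mathcal E)$ form a smooth ODE on $\{m>0\}$. Near any compact piece of its trajectory we again have the bound $|W|^2\le\mathcal E/\tilde m$. The same compactness argument and uniqueness therefore extend the convergence beyond $\lambda_0$.

Finally, (2.5) gives $\lim M(b)\le CJ(\lambda_0)$, and $\tau(\lambda_0)\le C\sqrt{\lambda_0-\lambda_c}$. ∎

Fix $\lambda_0$ so that $CI_1\sqrt{\lambda_0-\lambda_c}<M_0$. For large $k$ and $M(b)\le M_0$ we have $\tilde m(\lambda_0)>0$, so we may define
$$I(b)=\Big(\frac{\mathcal E^2}{4\tilde m}-J^2\Big)^{1/2}\Big|_{\lambda=\lambda_0}.$$
The radicand is nonnegative by (2.5). In Lemma 7, $I(b)$ converges to $I$.

Let $b_k$ be the first $b\geq0$ at which $M(b)=M_0$ or $I(b)=I_1$. This number is finite. Indeed, fix $k$ and suppose $M(b)\le M_0$. Then $w''=(k^2+V)w$ with $\int_{-\infty}^\lambda|V|\le C_ke^{2\lambda}$. So $|w|\ge\frac12be^{k\lambda}$ on a half-line independent of $b$, and this bounds $b$.

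By Lemma 7 and the choice of $\lambda_0$, we have $I(b_k)=I_1$ for large $k$. Every limit of solutions with $b\in[0,b_k]$ has $I\in[0,I_1]$.

### 5.2 Shooting

**Proposition 8.** *For large $k$ there is $b\in(0,b_k)$ such that $\gamma_b$ has $\zeta'>0$ throughout, and eventually follows an orbit of (3.7) with $c>0$ that converges to $Y(\beta_k)$.*

*Proof.* Call $b\in[0,b_k]$ *passing* if $\zeta'>0$ up to a time at which $\zeta>\zeta_k$. Call it *stopping* if $\zeta'>0$ throughout and the orbit converges to $Y(\beta_\infty)$ with $\beta_*-\delta<\beta_\infty<\beta_k$. These two sets are disjoint. They are relatively open by (5.1), continuous dependence and (O). The value $b=0$ is passing, because then $\zeta\to-1>\zeta_k$.

Take any sequence with $k\to\infty$ and $b\in[0,b_k]$, and extract a limit as in Lemma 7. In the limit, $\zeta'>0$ is equivalent to $H>0$. If $I=0$ or $y_\infty(I)>y_*$, then $b$ is passing for large $k$.

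Otherwise $y_\infty(I)\in[y_\flat,y_*]$. We have $n_w=\varepsilon W'+iqW-\varepsilon pW$. So at a fixed $\tau>0$,
$$|n_w|^2\to\mathcal E-2qJ=2r^2T^2(E-j)=r^2T^2(1-j)^2(1-a^2).$$
Also $W\ne0$, since $J>0$. Together with (3.3), this gives
$$c\to\frac{\Phi}{r^3}(1-j)>0,\qquad|P|^2\to\Lambda\sinh^2y\,(1-a^2).$$
By Lemma 6, both limits are arbitrarily small when $\tau$ is large. Since $c>0$ and $\zeta'>0$, we are on the branch $\nu>0$. Hence, for large $k$, Lemma 4 applies from that time on. The solution then either passes or converges to $Y(\beta_\infty)$ with $\beta_*-\delta<\beta_\infty\le\beta_k$.

As the sequence was arbitrary, this alternative holds for all $b\in[0,b_k]$ once $k$ is large.

For $b=b_k$ the limit has $y_\infty=y_\flat$. Taking first $\tau$ and then $k$ large, Lemma 4 keeps $\Gamma$ arbitrarily close to $\Psi_*(\beta_*-\delta/2)$. Since $c>0$ means $\Psi(\beta)>\Gamma$, we get $\beta<\beta_*-\delta/4$ for all later times. So $b_k$ is stopping.

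By connectedness, some $b$ is neither passing nor stopping. For this value, $\beta_\infty=\beta_k$. ∎

## 6. Smoothness across the horizon

**Lemma 9.** *Let $(U,P)$ solve*
$$\frac{dU}{d\zeta}=\mathcal F(\zeta,U,P),\qquad\Delta(\zeta,U)\frac{dP}{d\zeta}=\mathcal N(\zeta,U,P)$$
*on one side of $\zeta_k$, where $\mathcal F,\Delta,\mathcal N$ are smooth and $\Delta$ is scalar. Suppose that $(\zeta-\zeta_k)\Delta<0$ along the solution, and that as $\zeta\to\zeta_k$:*

- *$(U,P)$ converges;*
- *$\Delta\to0$ and $d\Delta/d\zeta\to0$;*
- *$\partial_P\mathcal N$ tends to a matrix with negative definite symmetric part.*

*Then all derivatives of $(U,P)$ have limits at $\zeta_k$. These depend only on the limit of $(U,P)$, and not on the side.*

*Proof.* Define a time $s$ by $d\zeta/ds=\Delta$. Then $s\to+\infty$ as $\zeta\to\zeta_k$. Let $P_l=d^lP/d\zeta^l$. Differentiating the second equation $l\ge1$ times gives
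$$\frac{dP_l}{ds}=\Big(\partial_P\mathcal N-l\frac{d\Delta}{d\zeta}\Big)P_l+\mathcal R_l(\zeta,U,P_0,\dots,P_{l-1}),$$
with $\mathcal R_l$ smooth. The coefficient of $P_l$ tends to the same stable matrix for every $l$. By induction $\mathcal R_l$ converges. Hence $P_l$ converges to the limiting value of $-(\partial_P\mathcal N)^{-1}\mathcal R_l$. ∎

**Proof of Theorem 2.** Apply Lemma 9, with $U=S$, to the orbits of Propositions 5 and 8. Here $\mathcal N$ is $\dot P$ multiplied by the positive factor $q(1-S\operatorname{Im}P)/\nu$, so (3.11) gives the last hypothesis.

Since $\Delta/c$ is smooth and positive and the orbits converge to $Y(\beta_k)$, we have $\dot\Delta/\Delta\to\bar\chi(\beta_k)=0$. Thus $d\Delta/d\zeta\to0$. The two orbits therefore join to a $C^\infty$ function $(S,P)$ of $\zeta$.

By (3.8), after multiplying the exterior profile by a constant phase, $f$ is smooth on $(-\infty,0]$. Together with the regularity on the axis, this gives $u_0\in C^\infty(\Omega)$.

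The graph is timelike and minimal away from $\zeta=\zeta_k$. At $\zeta_k$ its tangent space contains the null vectors $K\gamma$ and $v$, and
$$\langle K\gamma,v\rangle=q(1-S\operatorname{Im}P)>0.\tag{6.1}$$
So it is timelike there too, and minimal by continuity. ∎

## 7. Proof of Theorem 1

### 7.1 Reduction of the Born–Infeld equations

We treat two cases together. In the planar case, $x=(x_1,x_2)$, $\ell=1$ and $\mathbf e=\mathbf e_3$. In the axisymmetric case, $x$ is a Cartesian coordinate in a meridian half-plane, $\ell=1+x_1$ is the distance to the symmetry axis, and $\mathbf e=\mathbf e_1\times\mathbf e_2$. The circle $\mathcal S$ is $\{x=0\}$.

For $u=(u^1,u^2)$ and $\pi=(\pi^1,\pi^2)$, with values in $\mathbb R^2=\mathbb C$, set
$$B=\ell^{-1}\nabla u^1\times\mathbf e+\pi^2\mathbf e,\qquad D=\ell^{-1}\nabla u^2\times\mathbf e-\pi^1\mathbf e.\tag{7.1}$$
These fields are divergence free. With $\mathsf p_\mu=\partial_\mu u/\ell$ and $\mathsf G=\mathrm{Id}+\sum_{i=1}^2\mathsf p_i\otimes\mathsf p_i$, one computes
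$$\mathcal H^2=\det\mathsf G+\pi\cdot\mathsf G\pi .$$
A symmetric vector field $F$ has $\nabla\times F=\ell^{-1}\nabla(\ell F_{\mathbf e})\times\mathbf e+(\partial_1F_2-\partial_2F_1)\mathbf e$. So (BI) follows from
$$\partial_tu=\ell\,\mathcal H_\pi,\qquad\partial_t\pi=\partial_i\mathcal H_{\mathsf p_i}.$$

Let $\eta$ be the Minkowski metric on $\mathbb R^{1+2}$, and put
$$g_{\mu\nu}=\eta_{\mu\nu}+\mathsf p_\mu\cdot\mathsf p_\nu,\qquad L(\mathsf p)=\sqrt{-\det g}=\sqrt{\det\mathsf G}\,\sqrt{1-\mathsf p_0\cdot\mathsf G^{-1}\mathsf p_0}.$$
Call $\mathsf p$ *timelike* if $\det g<0$. The function $\mathcal H$ is the Legendre transform of $-L$ in $\mathsf p_0$. Hence (7.1), with $\pi=-L_{\mathsf p_0}$, solves (BI) whenever $\partial u/\ell$ is timelike and
$$\mathcal P(u):=\partial_\mu\big[L_{\mathsf p_\mu}(\partial u/\ell)\big]=0.\tag{7.2}$$
The fields are bounded if $\partial u/\ell$ stays in a compact set of timelike values.

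For $\ell=1$, (7.2) is the minimal surface system, so $u_0$ solves it. In general its principal part is $\ell^{-1}L\,\Pi\,g^{\mu\nu}\partial_\mu\partial_\nu u$, where $\Pi=\mathrm{Id}-g^{\mu\nu}\mathsf p_\mu\otimes\mathsf p_\nu$ is positive definite. So (7.2) is equivalent to a quasilinear wave system
$$g^{\mu\nu}(\partial u/\ell)\,\partial_\mu\partial_\nu u=\mathsf N(x,\partial u),\qquad\mathsf N(x,0)=0.\tag{7.3}$$
The slices $t=\text{const}$ are spacelike for it, and its propagation speed is at most one.

### 7.2 Bending the singular line into a circle

Let $\mathcal V_j$ be the space of smooth functions on $\Omega$ that are finite sums of terms $r^{j-i\omega}e^{il\theta}f_l(t/r)$. Let $\mathcal L$ be the linearization at $u_0$ of (7.2) with $\ell=1$.

**Lemma 10.** *For $j\ge2$, the map $\mathcal L:\mathcal V_j\to\mathcal V_{j-2}$ is onto.*

*Proof.* By homogeneity, the equation $\mathcal L\psi=F$ reduces to a system on $t=-1$. This system is rotation equivariant, and its principal part at $x=0$ is the Laplacian. The Dirichlet problem on a small disc is therefore uniquely solvable. Its solution is smooth and has finitely many angular modes. We extend it mode by mode.

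Up to bundle isomorphisms that respect the symmetries, $\mathcal L$ is the Jacobi operator of the graph. This is the wave operator of the normal connection plus a term of order zero. Use the coordinates $X=e^{\sigma A+\vartheta Z}(\zeta,1,f(\zeta))$, and an orthonormal normal frame transported by the rotational part of the group. Then $g=e^{2\sigma}\hat g(\zeta)$, and the connection coefficients are skew matrices depending only on $\zeta$.

The modes have the form $e^{j\sigma+il(\vartheta+\alpha\sigma)}V(\zeta)$, with $V\in\mathbb C^2$. With $\mathsf a^{\mu\nu}=|\det\hat g|^{1/2}\hat g^{\mu\nu}$, they satisfy
$$\mathsf a^{\zeta\zeta}V''+\mathsf BV'+\mathsf CV=\mathsf F,\qquad\tfrac12(\mathsf B+\mathsf B^*)=(\mathsf a^{\zeta\zeta})'+(2j+1)\mathsf a^{\zeta\sigma}.$$
The coefficients and the source are smooth on $(-\infty,0]$.

The leading coefficient is $\mathsf a^{\zeta\zeta}=\Delta|\det\hat g|^{-1/2}$. It vanishes only at $\zeta_k$, where its derivative also vanishes. At that point the gradient of $\zeta$ is a multiple of $K\gamma=p\partial_\sigma-q\partial_\vartheta$. The multiple is positive, by (6.1) and $v(\zeta)=\nu>0$. So $\mathsf a^{\zeta\sigma}>0$, and $\mathsf B$ has positive definite Hermitian part near $\zeta_k$.

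In the time $s$ defined by $d\zeta/ds=\mathsf a^{\zeta\zeta}$, we get
$$\frac d{ds}|V'|\le-C^{-1}|V'|+C(|V|+|\mathsf F|).$$
Let $\zeta_1$ be close to $\zeta_k$, on either side. On the interval between them,
$$\sup|V'|\le C\big(|V(\zeta_1)|+|V'(\zeta_1)|+\sup|\mathsf F|\big),$$
with $C$ independent of $\zeta_1$. So $V$ has a limit at $\zeta_k$, and then $V'$ tends to the limit of $\mathsf B^{-1}(\mathsf F-\mathsf CV)$. By Lemma 9, every solution is smooth up to $\zeta_k$, with Taylor series determined by $V(\zeta_k)$.

On the exterior side, take $V'(\zeta_1)=0$. The affine map $V(\zeta_1)\mapsto V(\zeta_k)$ has linear part $\mathrm{Id}+O(|\zeta_1-\zeta_k|)$, so it is onto. We can therefore match the interior solution smoothly, and continue the linear ODE to $\zeta=0$. ∎

In the axisymmetric case, expand $\ell^{-1}=\sum(-x_1)^i$, and Taylor expand $L_{\mathsf p}$ about $\partial u_0$. The function $L$ is invariant under rotations of the domain and of the target. So the tensors $D^iL(\partial u_0)$ are trigonometric polynomials in $\theta$, and every term in the expansion of $\mathcal P$ lies in some $\mathcal V_j$.

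The expansion of $\mathcal P(u_0)$ at the origin begins in $\mathcal V_0$. Adding $u_i\in\mathcal V_{i+1}$, $i\geq1$, changes the $\mathcal V_{i-1}$ term by $\mathcal Lu_i$ and leaves the lower terms unchanged. By Lemma 10 we can cancel all terms successively.

Borel summation, with cutoffs shrinking to the origin, then gives a smooth function $\tilde u\sim\sum_{i\geq0} u_i$ near the origin in $\Omega$. With $d=|t|+|x|$, it satisfies
$$\partial^\mu(\tilde u-u_0)=O(d^{2-|\mu|}),\qquad\partial^\mu\mathcal P(\tilde u)=O(d^\infty)\tag{7.4}$$
for every multi-index $\mu$. In the planar case we simply take $\tilde u=u_0$.

### 7.3 Localization and exact solution

Choose cutoffs $0\le\chi_1,\chi_2\le1$ in $x$, supported in a small disc. Take $\chi_1=1$ near $0$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Replace $\tilde u$ by
$$\chi_2\,\tilde u(0,x)+\chi_1\big(\tilde u(t,x)-\tilde u(0,x)\big).$$
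For a given spatial gradient, the timelike velocities form a convex set containing $0$. So $\partial\tilde u/\ell$ stays in a compact set of timelike values on $t=0$. By (7.4) and continuity, the same holds for small $|t|$.

Next we solve (7.3) to infinite order on $t=0$, by adding a formal series $\sum_{i\ge2}t^i\phi_i(x)$. The equation determines the $\phi_i$ recursively, and they are supported in the same disc. Every term in the recursion contains a derivative of the error or of an earlier $\phi_i$. The other factors grow at most like a power of $1/|x|$. By (7.4) and induction, each $\phi_i$ is smooth and vanishes to infinite order at $x=0$.

A second Borel summation gives a compactly supported, uniformly timelike function $U$. It satisfies (7.4) and $|\partial^\mu\partial U|\le C_\mu|t|^{-|\mu|}$. Its error $\mathsf E$ in (7.3) is $O(|t|^\infty)$, together with all derivatives.

Let $t_n\uparrow0$. Solve (7.3) backwards from $t_n$ with the Cauchy data of $U$, and write the solution as $U+\psi_n$. Then
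$$g^{\mu\nu}\big(\partial(U+\psi_n)/\ell\big)\,\partial_\mu\partial_\nu\psi_n=\mathsf R(t,x,\partial\psi_n)\,\partial\psi_n-\mathsf E .$$
Here $|\nabla_x^\mu\mathsf R|\le C_\mu|t|^{-1-|\mu|}$, and the same holds for the derivatives of $\mathsf R$ in its last argument. By finite speed of propagation, the supports stay in $|x|\le1/2$ for small $|t|$. Put
$$\|\psi\|_{s,t}=\sum_{|\mu|\le s}|t|^{|\mu|}\,\|\nabla^\mu\partial\psi(t)\|_{L^2}.$$

Suppose that $|\partial\psi_n|+|t||\nabla\partial\psi_n|$ stays below a small fixed constant. The metric is then uniformly Lorentzian, with first derivatives $O(1/|t|)$. The standard energy and Moser estimates give, for every integer $s\geq0$,
$$\|\psi_n\|_{s,t}\le C_s\int_t^{t_n}\Big(\frac{|t|}{|t'|}\Big)^{C_s}\|\mathsf E(t')\|_{H^s}\,dt'=O(|t|^\infty),$$
uniformly in $n$. By Sobolev's inequality,
$$|\partial\psi_n|+|t||\nabla\partial\psi_n|\le C|t|^{-1}\|\psi_n\|_{3,t}.$$
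So the assumption is recovered, and the solution exists, on $[-t_0,t_n]$ for some $t_0>0$ independent of $n$.

A subsequence converges to an exact solution $u=U+\psi$ on $[-t_0,0)$. By the estimates and the equation, all derivatives of $\psi$ are $O(|t|^\infty)$.

Define $(B,D)$ by (7.1). These fields solve (BI), have compact support, and are smooth except at $t=0$, $x=0$. They are bounded, because $\partial u/\ell$ stays in a compact set of timelike values.

The upper bound in assertion 3 follows from $|\partial^2u|\le C/|t|$. For the lower bound, note that the components of $B$ and $D$ orthogonal to $\mathbf e$ are rotations of $\nabla u^1/\ell$ and $\nabla u^2/\ell$. Near the origin, $\nabla^2u=\nabla^2u_0+O(1)$. Since $u_0\ne0$ has angular mode $k\ge2$, there is a point $x_0$ with $\nabla^2u_0(-1,x_0)\neq0$. By self-similarity, $|\nabla^2u_0(t,|t|x_0)|$ is a positive multiple of $1/|t|$. After decreasing $t_0$, this proves Theorem 1. ∎
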